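\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\la}{\langle}
\newcommand{\rn}{\rangle}
\newcommand{\pt}{{\mathrm{pt}}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}
\title{The Growth Law for Rational Curves in Homogeneous Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove a complete large degree asymptotic expansion for the number of
rational curves satisfying incidence conditions in any homogeneous space
$G/P$ of dimension at least three, and in any projective hypersurface of
dimension and index at least three. The critical exponent is universal:
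the Gromov-Witten potential has the singularity that Di Francesco and
Itzykson predicted for the plane. The proof uses positivity and
associativity, and needs no recursion for the numbers.
\end{abstract}
\maketitle
\pagestyle{plain}

\section{Introduction}

The genus zero Gromov-Witten invariants of a homogeneous space count
rational curves through subvarieties in general position. When the
number of subvarieties is small, the invariants are governed by linear
differential equations. The theorems of Givental \cite{Gi} and Kim
\cite{Ki} carry these equations over to hyperplane sections. The
classical enumerative problems, however, impose a number of conditions
proportional to the degree of the curve. Their answers are governed by
the nonlinear associativity equations \cite{KM}, and it is hard to read
from those equations even how large the answers are.

For the number $N_d$ of plane rational curves of degree $d$ through
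$3d-1$ points, Di Francesco and Itzykson \cite{DI} predicted
\[ N_d/(3d-1)!\sim b\,a^d\,d^{-7/2}. \]
The exponent is that of planar maps. Zinger \cite{Z2} examined their
argument and proposed further growth conjectures, and Tian and Wei
\cite{TW} proved the prediction. These works use the ordinary
differential equation to which associativity reduces for the plane.
No such equation is available for a general homogeneous space, whose
cohomology need not be generated by divisors. In this paper we prove
the growth law for all homogeneous spaces of dimension at least three.

\bigskip

Let $X=G/P$ have dimension $n\ge 3$ and Picard number $\rho$. Degrees
of cohomology classes are complex degrees. A {\em system of conditions}
is a list $\alpha_0,\dots,\alpha_r$ of nonzero homogeneous classes of
degree at least $2$, each a sum of Schubert classes, such that
\begin{itemize}
\item every Schubert class of degree at least $2$ occurs in exactly one
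$\alpha_l$;
\item $\alpha_0$ is the only member of degree $2$, and there is only one
member of degree $n-1$.
\end{itemize}
The basic example is $D^2,D^3,\dots,D^n$ for a very ample divisor $D$.
It corresponds to curves meeting linear subspaces. In degrees other than
$2$ and $n-1$ one may also list the Schubert classes one by one.

Put $k=\rho+r$ and identify $H_2(X,\ZZ)$ with $\ZZ^\rho$ by the Schubert
curves. For $x=(\beta,m_1,\dots,m_r)\in\ZZ_{\ge0}^k$ let
\[ d=\int_\beta c_1(TX),\qquad
   m_0=d+n-3-\sum_{l\ge1}(\deg\alpha_l-1)m_l . \]
If $m_0\ge0$, let $N(x)$ be the genus zero invariant of class $\beta$
with $m_l$ insertions of $\alpha_l$, for $l=0,\dots,r$. It counts the
rational curves of class $\beta$ meeting $m_l$ general translates of a
cycle of class $\alpha_l$ for every $l$, the points of incidence being
marked. All the $m_l$ grow linearly along the rays of the open cone
\[ \cP=\Big\{x\in\RR_{>0}^k \ \Big|\
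        d>\sum_{l\ge1}(\deg\alpha_l-1)m_l\Big\}. \]

\begin{theorem}\label{thmmain}
There are a nonempty open convex cone $\cC\subset\cP$ and real analytic
functions $S,A_0,A_1,\dots$ on $\cC$ with the following properties. The
function $S$ is concave and homogeneous of degree $1$, the $A_j$ are
homogeneous of degree $0$, and $A_0>0$.

1) As $x\to\infty$ in a closed subcone of $\cC\cup\{0\}$, there is a
uniform asymptotic expansion
\[ \frac{N(x)}{m_0!\,m_1!\cdots m_r!}\ \sim\
   e^{S(x)}\,d^{-\frac72-\frac{k-1}2}
   \Big(A_0(x)+\frac{A_1(x)}{d}+\frac{A_2(x)}{d^2}+\cdots\Big). \]

2) In a closed subcone of $(\cP\setminus\overline{\cC})\cup\{0\}$ only
finitely many $N(x)$ are nonzero.

The same statements hold for a smooth hypersurface
$X\subset\PP^{n+1}$ of degree at most $n-1$, where $n\ge3$, with the
conditions $D^2,\dots,D^n$ given by the hyperplane class.
\end{theorem}

\bigskip

{\it Remarks:}
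0. By 2), the expansion covers the interior of the whole range of
directions in $\cP$ in which there are curves to count. For linear
subspaces the exponent of $d$ is $-(n+\rho+4)/2$.

1. The exponent $7/2$ comes from a square root branch point of the second
derivatives of the potential (Lemma \ref{lemfold}). The remaining
$(k-1)/2$ comes from a Gaussian integral.

2. We do not assume that quantum cohomology is semisimple. The function
$S$ is, up to sign, the support function of the logarithmic domain of
convergence of the potential. We have no closed formula for it.

3. The theorem does not treat the faces of $\cP$, such as curves through
points only. It does not separate the Schubert classes of degree $2$, or
those of degree $n-1$. It says nothing about higher genus or about
Calabi-Yau hyperplane sections.

4. Perron-Frobenius theory was applied to small quantum cohomology by
Rietsch \cite{Ri}, Galkin, Golyshev and Iritani \cite{GGI}, and Cheong
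and Li \cite{CL}. The flow in section \ref{secfold} is Dubrovin's
isomonodromic flow \cite{Du} for one canonical coordinate. The extension
argument in section \ref{secper} is a quasilinear form of Zerner's
\cite{Ze}. The passage from singularities to coefficients is standard
\cite{FS}.

\smallskip

{\it Notation:}
We write $\la\,,\rn$ for the Poincar\'e pairing, $uv$ for the cup product
and $u*v$ for the quantum product. For a class $v$, the symbol $v_j$
denotes its component of degree $j$, and $v^a$ its coordinate along a
basis element $\sigma_a$. Inequalities between vectors or matrices are
meant entry by entry. The letters $C$ and $\kappa$ denote positive
constants, which may change from line to line.

\smallskip

{\it Structure of the paper:}
Section 2 defines the class of positive potentials, for which we prove
the theorem. Section 3 studies the Perron vector and derives a quadratic
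identity for it. Section 4 finds the singularity of the potential at a
boundary point where the second derivatives are finite. Section 5 proves
this finiteness, and section 6 excludes further singularities of the same
modulus. Section 7 extracts the coefficients. Sections 8 and 9 check that
flag manifolds and hypersurfaces have positive potentials.

\section{Positive potentials}

\subsection{The definition}
Let $H=H^0\oplus\dots\oplus H^n$, with $n\ge3$ and $H^0=\RR$, be a finite
dimensional commutative graded real algebra with an invariant symmetric
pairing. Suppose it has a homogeneous basis $\{\sigma_a\}$, of degrees
$|a|$, and an involution $a\mapsto a^*$ such that
\[ \sigma_0=1,\qquad |a^*|=n-|a|,\qquad
   \la\sigma_a,\sigma_b\rn=\delta_{a^*,b}. \]
We write $\pt$ for the index $0^*$ and reserve the letter $\gamma$ for
indices of degree $n-1$. Fix $c\in H^1$ with positive integer
coordinates.

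For $t=\sum t_a\sigma_a$ put $y_a=t_a$ if $|a|=1$ and $y_a=\log t_a$ if
$|a|\ge2$. Consider a series
\[ \Phi=\sum_\ell\varphi_\ell\,e^{\ell\cdot y}, \]
where $\ell=(\ell_a)_{a\ne0}$ runs over vectors of nonnegative integers.
Let $\beta=(\ell_a)_{|a|=1}$ and $d(\ell)=\sum_{|a|=1}c^a\ell_a$. Put
\[ F=\tfrac16\la t^2,t\rn+\Phi,\qquad
   \la\sigma_a*\sigma_b,\sigma_e\rn=\partial_a\partial_b\partial_eF, \]
where $\partial_a=\partial/\partial t_a$. We abbreviate
$\partial_a\partial_b\Phi$ to $\Phi_{ab}$. We call $\Phi$ a {\em positive
potential} if the following hold.

\begin{description}
\item[a)] The structure constants of $H$ are nonnegative, and every basis
element of degree $j$ occurs in $c^j$.
\item[b)] $\varphi_\ell\ge0$, and $\varphi_\ell=0$ unless $\beta\ne0$ and
$\sum_a(|a|-1)\ell_a=d(\ell)+n-3$.
\item[c)] The product $*$ is associative, and the nonnegative matrix $c*$
at $t=0$ is irreducible.
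\item[d)] Some nonzero $\varphi_\ell$ has $\ell_a\ge3$ for all $a$. For
each coordinate vector $\beta$, some nonzero $\varphi_\ell$ has this
$\beta$ and $\sum_{|a|=2}\ell_a\ge2$.
\item[e)] $\Phi$ converges for some real $y$.
\end{description}

Systems of conditions are defined as in the introduction, with the
$\sigma_a$ in place of Schubert classes. For $z\in\CC^k$ let
\begin{equation}\label{slice}
 t(z)=\sum_{|a|=1}z_a\sigma_a+\alpha_0+\sum_{l\ge1}e^{z_l}\alpha_l .
\end{equation}
In the coordinates $y$ this is an affine subspace $\cL$. The numbers
$N(x)$ are defined by
\[ \Phi(t(z))=\sum_x\frac{N(x)}{m_0!\cdots m_r!}\,e^{x\cdot z}. \]
For a Gromov-Witten potential they are the numbers of the introduction.

\begin{theorem}\label{thmpos}
The conclusions of Theorem \ref{thmmain} hold for every positive
potential and every system of conditions.
\end{theorem}

\subsection{The domain of convergence}
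Regard $c$ as a vector in $y$-space with zero entries in degrees at least
$2$, and put
\[ g(y)=\inf\{s\ |\ \Phi(y-sc)<\infty\},\qquad \Omega=\{g<0\}. \]
By b) we have $|\ell|\le Cd(\ell)$ whenever $\varphi_\ell\ne0$. With e)
this shows that either $g\equiv-\infty$ or $g$ is finite and Lipschitz.
The first case is excluded in Lemma \ref{lembal}. The function $g$ is
convex and nondecreasing in each variable, and $g(y+sc)=g(y)+s$. The
potential is holomorphic where $\re y\in\Omega$.

We will use Pringsheim's theorem in this form: for real $y$, if the
function $s\mapsto\partial_c^2\Phi(y+sc)$ continues analytically along
$(-\infty,s_1]$, then $y+s_1c\in\Omega$.

\subsection{The Euler operator}
Let $B$ be the self-adjoint operator with
$\la B\sigma_a,\sigma_b\rn=\partial_a\partial_bF$. Then $\partial_pB=p*$
for $p\in H$. Let
\[ E=c+\sum_a(1-|a|)t_a\sigma_a,\qquad U=E*,\qquad
   \mu\sigma_a=(|a|-\tfrac n2)\sigma_a . \]
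The operator $\mu$ is skew-adjoint. Condition b) says that
$E\Phi=(3-n)\Phi$. Differentiating twice we get
\begin{equation}\label{U}
 \la U\sigma_a,\sigma_b\rn
 =(1+|a|+|b|-n)\la B\sigma_a,\sigma_b\rn+\la c\sigma_a,\sigma_b\rn ,
\end{equation}
that is, $U=c+B+[B,\mu]$. In particular $U$ is a function of $B$ alone.
The variable $t_0$ only adds a scalar to $B$ and to $U$. We set $t_0=0$,
except when we follow the flow of section \ref{secfold}.

\subsection{The idea of the proof of theorem \ref{thmpos}}
On $\Omega$ the quantum products have a common positive eigenvector $v$.
It is proportional to an idempotent, and along the flow of this
idempotent $B$ satisfies an ordinary differential equation. The flow is
regular where it reaches the boundary of $\Omega$, but the velocity of
$t$ vanishes there. Convexity forces this zero to be simple, and this
gives a square root singularity.

Two more facts are needed: $B$ is finite on the boundary, and there are
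no other singularities of the same modulus. The obstacle to both is that
(\ref{U}) has coefficients of both signs. We overcome it with a quadratic
identity for eigenvectors of $U$ whose coefficients are all nonnegative.

\section{The Perron vector}

\begin{lemma}\label{lemper} {\bf Perron Lemma}

For $y\in\Omega$ the operators $p*$ have a common eigenvector $v>0$,
unique up to scale. Their eigenvalues on it are
$\lambda(p)=\la p,v\rn/\la1,v\rn$. The function $u=\lambda(E)$ has the
following properties.

1) $\partial_pu=\lambda(p)$, $u>0$, and $u$ is a convex function of $y$.

2) $u$ is a simple eigenvalue of $U$. The difference between $u$ and the
largest real part of another eigenvalue is positive, and it increases in
the direction $c$.
\end{lemma}

{\bf Proof.}
The matrix $M=c*$ is nonnegative, and its entries are positive wherever
they are positive at $t=0$. So it is irreducible. By the Perron-Frobenius
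theorem it has a simple eigenvalue with a positive eigenvector $v$, and
its other eigenvalues have smaller real part. Every $p*$ commutes with
$M$ and so preserves $\RR v$. Pairing $p*v=\lambda(p)v$ with $1$ gives
the formula for $\lambda$.

Let $Q$ be a differentiable family of projectors commuting with all
quantum products. Then $\tr(U\partial_pQ)=0$ and $\tr(Q[p*,\mu])=0$, so
\begin{equation}\label{trace}
 \partial_p\tr(QU)=\tr(Q\,p*).
\end{equation}
For the orthogonal projector onto $v$ this says
$\partial_pu=\lambda(p)$.

Now move along $y+sc$. As $s\to-\infty$, the operator $U$ tends to cup
product with $E$, which is nilpotent. Hence
\[ u(y)=\int_{-\infty}^0\lambda(c)(y+sc)\,ds>0. \]
The nonzero entries of $M$ are log-convex in $y$. By Kingman's theorem
\cite{Kin} so is its Perron root $\lambda(c)$. Thus $u$ is convex.

Label the eigenvalues of $U$ on $v^\perp$ by continuous functions
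$u_i(s)$. Off a discrete set of $s$ these functions and their spectral
projectors in $v^\perp$ are analytic. By (\ref{trace}), $u_i'(s)$ is an
average of eigenvalues of $M$ on $v^\perp$. Therefore $u-\re u_i$ is
strictly increasing. It tends to $0$ at $-\infty$, which proves 2). \qed

\bigskip

Let $f_j=-1$ for $j\le1$, $f_j=1$ for $j\ge n-1$, and $f_j=0$ otherwise.
Put
\[ w_{ij}=\tfrac12(f_i+f_j)(1+i+j-n). \]
Since $f$ is nondecreasing and $f_{n-j}=-f_j$, we have $w_{ij}\ge0$, and
$w_{ij}=0$ if $i+j$ is $n-1$ or $n$. Also
\begin{equation}\label{weights}
 w_{00}=w_{n-1,n-1}=n-1,\qquad w_{1j}>0\ \text{ for }1\le j\le n-3 .
\end{equation}

\begin{lemma}\label{lembal} {\bf Balance Lemma}

1) Let $B$ be any complex self-adjoint operator and let $\nu$ be an
eigenvector of $c+B+[B,\mu]$. Then
\begin{equation}\label{balance}
 \la c\,\nu_1,\nu_{n-2}\rn=\sum_{i,j}w_{ij}\la B\nu_i,\nu_j\rn .
\end{equation}

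2) Let $y\in\Omega$ and scale the Perron vector so that $\la c,v\rn=1$.
Then $v^a\le1/t_{a^*}$ for $|a|\le n-2$, and
\begin{equation}\label{bound}
 \sum_\gamma\Phi_{\gamma\gamma}\,(v^\gamma)^2\ \le\
 \la c\,v_1,v_{n-2}\rn\ \le\ C\max_{|a|\ge2}t_a^{-2},
\end{equation}
where $C$ does not depend on $y$.

3) The function $g$ is finite. Its restriction to $\cL$ is not constant
in any one of the $k$ coordinates of $z$.
\end{lemma}

{\bf Proof.}
The operator $f$ which acts on $H^j$ by $f_j$ is skew-adjoint. So
$\la U\nu,f\nu\rn=0$. Expand this by (\ref{U}). The terms with $B$ give
the right side of (\ref{balance}). The terms with $c$ give
\[ \tfrac12\sum_i(f_i-f_{i+1})\la c\,\nu_i,\nu_{n-1-i}\rn
   =-\la c\,\nu_1,\nu_{n-2}\rn . \]

For 2), the inequality $\lambda(E)>0$ reads
$\sum_{|a|\ge2}(|a|-1)t_av^{a^*}<\la c,v\rn$. This bounds the $v^a$ and
gives the second inequality in (\ref{bound}). The classical part of
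$\la Bv_i,v_j\rn$ involves only the $t_e$ with $|e|=n-i-j$, and
$w_{ij}=0$ when this degree is $0$ or $1$. So every term on the right of
(\ref{balance}) is nonnegative. Keeping $i=j=n-1$ we get the first
inequality.

If 3) failed, we could send a coordinate of $z$ to $+\infty$ inside
$\Omega$ with the others fixed. By d) every $\Phi_{\gamma\gamma}$ would
tend to infinity. The right side of (\ref{bound}) would stay bounded,
and $\max_\gamma v^\gamma$ is bounded below because $\la c,v\rn=1$. This
contradicts (\ref{bound}). \qed

\smallskip

{\it Example:} For $\PP^3$ with the basis $1,D,D^2,D^3$, the identity
(\ref{balance}) is
\[ 2(v^1)^2=t_3(v^0)^2+t_2v^0v^1+\Phi_{22}(v^2)^2
            +3\Phi_{23}v^2v^3+2\Phi_{33}(v^3)^2 . \]
At $t=0$ we have $v=(1,1,1,1)$, and the identity says that one line
passes through two points.

\section{The fold}\label{secfold}

A real point $y^\circ$ with $g(y^\circ)=0$ is called {\em finite} if
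$\sum\varphi_\ell|\ell|^2e^{\ell\cdot y^\circ}<\infty$. At such a point
$t$, $B$ and $U$ have values $t^\circ$, $B^\circ$ and $U^\circ$.

\begin{lemma}\label{lemfold} {\bf Fold Lemma}

Let $y^\circ$ be a finite point.

1) Along $y^\circ-sc$, as $s\downarrow0$, the Perron vector with
$\la v,v\rn=1$ tends to an eigenvector $v\ge0$ of $U^\circ$. It satisfies
$\la1,v\rn=0$, $\la c,v\rn>0$, and $v^a>0$ for $|a|\le1$.

2) $g$ is analytic near $y^\circ$, and $dg=\la v,dt\rn/\la v,c\rn$ at
$y^\circ$. For complex $y$ near $y^\circ$ we have
$\re g(y)\le g(\re y)$.

3) For $y$ near $y^\circ$ with $\re y\in\Omega$, the operator $B$ is a
holomorphic function of $y$ and $\sqrt{-g(y)}$. Moreover
\[ \partial_c^2\Phi=R_0(y)-R_1(y)\sqrt{-g(y)}, \]
with $R_0$ and $R_1$ holomorphic at $y^\circ$ and $R_1(y^\circ)>0$.
\end{lemma}

The proof takes the rest of this section.

\subsection{The flow}
By Lemma \ref{lemper} the limit $u^\circ>0$ of $u$ along the ray is a
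simple eigenvalue of $U^\circ$. For self-adjoint $B$ near $B^\circ$, the
operator $c+B+[B,\mu]$ therefore has a simple eigenvalue $u$ near
$u^\circ$. Its projector is $\Pi=\la v,\cdot\rn v$ with $\la v,v\rn=1$.
The functions $u$, $v$ and
\[ \psi=\la1,v\rn \]
are holomorphic in $B$. We choose the sign so that $v(B^\circ)$ is the
limit of the Perron vectors.

At $B^\circ$, formula (\ref{U}) gives
\[ uv^0=\sum_{j\ge1}(1+j)\la B\sigma_\pt,v_j\rn,\qquad
   uv^{\gamma^*}=\la c\,v_0,\sigma_\gamma\rn
     +\sum_{j\ge1}j\la B\sigma_\gamma,v_j\rn . \]
All terms are nonnegative, and $\Phi_{\pt,b}>0$ for $b\ne0$ by d). Since
$v\ne0$, the first equation forces $v^0>0$. The second then gives
$v^a>0$ for $|a|=1$. Finally $\la E,v\rn=u\psi\ge0$ gives
$\la c,v\rn\ge(n-1)t_\pt v^0>0$.

Near $p^\circ=(t^\circ,B^\circ)$, in the space of pairs $(t,B)$, consider
the holomorphic flow $\Theta_\tau$ of
\begin{equation}\label{flow}
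 \dot t=\Pi(1)=\psi v,\qquad \dot B=\Pi .
\end{equation}
We have $\dot U=\Pi+[\Pi,\mu]$ and $\la v,\mu v\rn=0$. Differentiating
$Uv=uv$ we find
\begin{equation}\label{vdot}
 \dot u=1,\qquad (U-u)\dot v=\mu v .
\end{equation}
Let $\Gamma$ be the graph of $B$ over $\{\re y\in\Omega\}$, with $t_0$
arbitrary. On $\Gamma$ the projector $\Pi$ is a polynomial in $E*$, so it
is quantum multiplication by $\Pi(1)$. Hence (\ref{flow}) is tangent to
$\Gamma$.

\smallskip

{\it Claim:} For small $\tau>0$ the point $\Theta_{-\tau}(p^\circ)$ lies
on $\Gamma$.

{\it Proof:} Let $p_s\in\Gamma$ be the point over $y^\circ-sc$, for small
$s>0$. As long as the backward trajectory of $p_s$ lies on $\Gamma$, the
vector $v$ is the Perron vector, since both belong to simple eigenvalues
which vary continuously. Then $\psi v>0$, so all coordinates of $t$
decrease in backward time and $g\le-s$. Thus the trajectory stays on
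$\Gamma$ for a time independent of $s$. Letting $s\to0$, we see that
$v\ge0$ and $\psi\ge0$ on the backward trajectory of $p^\circ$.

Suppose $\psi$ vanished identically on it. Then $t(-\tau)=t^\circ$. The
points $\Theta_{-\tau}(p_s)\in\Gamma$ converge to $(t^\circ,B(-\tau))$,
so $B(-\tau)\ge B^\circ$ by Fatou's lemma. This is impossible, because
$\dot B=\Pi$ is nonnegative and nonzero. Since $\psi$ is analytic,
\[ I(\tau):=\int_{-\tau}^0\psi\ >0\quad\text{ for small }\tau>0. \]
As $v^a>0$ for $|a|=1$, we obtain
\begin{equation}\label{inside}
 y(-\tau)\le y^\circ-\kappa I(\tau)\,c .
\end{equation}
So $y(-\tau)\in\Omega$, and the claim follows from the continuity of $B$
on $\Omega$.

\smallskip

Fix a small $\delta>0$. Let $\Sigma$ be the image under $\Theta_\delta$
of a small neighborhood of $\Theta_{-\delta}(p^\circ)$ in $\Gamma$. It is
a germ of a complex manifold at $p^\circ$, defined over $\RR$ and tangent
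to the flow. It coincides with $\Gamma$ near $p_s$ for small $s>0$.

\subsection{The tangent space}
A tangent vector $(t',B')$ to $\Gamma$ has $B'=t'*$. Denote by $u'$, $v'$
and $\psi'$ the derivatives along it. By Lemma \ref{lemper},
\begin{equation}\label{tangent}
 \la v,t'\rn=\psi u' .
\end{equation}
By analytic continuation this holds on $\Sigma$.

Suppose $u'=0$ and carry the tangent vector along the flow. Then $u'$
remains zero by (\ref{vdot}), so $\la v,t'\rn=0$ at all times. Also
$\dot t'=\psi'v+\psi v'$ and $\la v,v'\rn=0$. Differentiating
$\la v,t'\rn=0$ we get
\begin{equation}\label{variation}
 \psi'=-\la\dot v,t'\rn,\qquad
 \dot t'=-\la\dot v,t'\rn v+\psi v' .
\end{equation}

\smallskip

{\it Claim:} A tangent vector to $\Sigma$ at $p^\circ$ with $t'=0$ and
$u'=0$ is zero.

{\it Proof:} By (\ref{variation}) and Gronwall's inequality,
$|t'(-\tau)|\le CI(\tau)$. By (\ref{inside}), the third derivatives of
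$F$ at $t(-\tau)$ are at most
\[ C+C\sum\varphi_\ell|\ell|^3
     e^{\ell\cdot y^\circ-\kappa I(\tau)d(\ell)} . \]
This is $o(1/I(\tau))$ as $\tau\to0$, by dominated convergence, because
$y^\circ$ is finite. Hence $B'(-\tau)=t'(-\tau)*$ tends to zero, and
$B'(0)=0$.

\smallskip

If $\psi(p^\circ)\ne0$, the claim and (\ref{tangent}) show that $t$ is a
coordinate system on $\Sigma$. Then $B$ continues analytically through
$y^\circ$, against Pringsheim's theorem. So $\psi(p^\circ)=0$, and 1) is
proved.

It follows that at $p^\circ$ the kernel of $dt$ is spanned by $(0,\Pi)$,
and that $dt$ maps $\{u'=0\}$ isomorphically onto $v^\perp$. We have
$\dot v\in v^\perp$, and $\dot v\ne0$ by (\ref{vdot}) since $v^0>0$. The
pairing is nondegenerate on $v^\perp$. So (\ref{variation}) gives
$d\psi\ne0$ at $p^\circ$. Translation in $t_0$ preserves $\Sigma$ and
$\psi$, so $d\psi\ne0$ also on $\Sigma_0=\Sigma\cap\{t_0=0\}$.

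\subsection{Proof of Lemma \ref{lemfold}}
Let $\xi$ be the covector $\la v,dt\rn$ at $y^\circ$, so that
$\xi(c)>0$. Write $y=y^\circ+sc+w$ with $\xi(w)=0$. By the above, $(u,w)$
are coordinates on $\Sigma_0$, and the function $s(u,w)$ has $ds=0$ at
$p^\circ$. By (\ref{tangent}),
\[ \partial s/\partial u=\psi/\la v,c\rn . \]
So the row of the Hessian of $s$ which belongs to $u$ is nonzero at
$p^\circ$.

On $\Omega$ the function $u$ is convex in $(s,w)$ and increasing in $s$.
Hence $s(u,w)$ is concave near the points of the ray $w=0$, $s<0$. By
continuity its Hessian at $p^\circ$ is negative semidefinite. A nonzero
row of a semidefinite matrix has a nonzero diagonal entry. Therefore
\[ \partial^2s/\partial u^2<0\quad\text{ at }p^\circ . \]

We can thus write $s=s_0(w)-\zeta^2$, where $(\zeta,w)$ are real analytic
coordinates on $\Sigma_0$, $\partial\zeta/\partial u<0$ and $ds_0(0)=0$.
At $p^\circ$ we have $\partial t/\partial u=0$ and
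$\partial B/\partial u=\Pi$. So the derivative of $\partial_c^2\Phi$ in
$u$ is $\la v,c\rn^2>0$, and its derivative in $\zeta$ is negative.

Fix a small $\zeta_1>0$. The point $(\zeta_1,w)$ lies on $\Gamma$ for all
sufficiently small real $w$. Decreasing $\zeta$ continues
$\partial_c^2\Phi$ along the ray up to $s=s_0(w)$, where it has a branch
point. By Pringsheim's theorem $g(y)=s-s_0(w)$. This proves 2) and 3) for
real $y$.

The relation $(\partial_c^2\Phi-R_0)^2=-R_1^2g$ persists for complex $y$
near $y^\circ$ with $\re y\in\Omega$. Since $dg\ne0$ and the left side is
a square, $g$ has no zeros there. Now $g$ vanishes at $y-g(y)c$. So the
real part of this point is not in $\Omega$, which says
$\re g(y)\le g(\re y)$. The principal square root is therefore defined,
and 3) follows by analytic continuation. \qed

\section{Finiteness on the boundary}

A subgradient $\xi$ of $g$ satisfies $\xi\ge0$ and $\xi\cdot c=1$.

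\begin{lemma}\label{lemfin} {\bf Finiteness Lemma}

Suppose $g(y^\circ)=0$ and $g$ has a subgradient $\xi$ at $y^\circ$ with
$\xi_a>0$ for all $|a|=1$. Then $y^\circ$ is finite.
\end{lemma}

{\bf Proof.}
Let $y'$ be any point with $g(y')=0$. Along $y'-sc$ the Perron root
$\lambda(c)$ increases as $s\downarrow0$. We show that it tends to
infinity. Every entry of $c*$ can be completed to a cycle by entries
which are bounded below, by irreducibility. So if $\lambda(c)$ were
bounded, then $c*=\partial_cB$ would be bounded, and $y'$ would be
finite. But then $\lambda(c)=\la c,v\rn/\la1,v\rn\to\infty$ by Lemma
\ref{lemfold}.

Since $u$ is convex and positive, $\nabla u(y)\cdot(y''-y)\le u(y'')$ for
$y,y''\in\Omega$. Divide by $\lambda(c)=\nabla u\cdot c$. We see that
every limit of $\nabla u/\lambda(c)$ along the ray is a subgradient of
$g$ at $y'$. It equals $\nabla g(y')$ if $g$ is differentiable there.

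The subgradients of a finite convex function at a point form the convex
hull of the limits of its gradients \cite[Theorem 25.6]{Ro}. Hence every
subgradient of $g$ at $y^\circ$ lies in the convex hull of the set $Z$ of
limits of $\nabla u/\lambda(c)$ as $y\to y^\circ$ in $\Omega$. With the
scaling $\la c,v\rn=1$, the entries of $\nabla u/\lambda(c)$ are
$v^{a^*}$ for $|a|=1$ and $t_av^{a^*}$ for $|a|\ge2$.

We use (\ref{bound}) twice. First, by the hypothesis, for each $\gamma$
there is a sequence $y\to y^\circ$ in $\Omega$ on which $v^\gamma$ is
bounded below. By (\ref{bound}) and Fatou's lemma,
\begin{equation}\label{curves}
 \Phi_{\gamma\gamma}(y^\circ)<\infty\quad\text{ for all }\gamma .
\end{equation}
Second, near $y^\circ$ the left side of (\ref{bound}) is bounded below,
by d), and $v_{n-2}$ is bounded above. So $|v_1|$ is bounded below. Let
$\mathbf e$ be the vector with entries $1$ at the indices $\gamma$ and
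$0$ elsewhere. There is then $\kappa>0$ such that
$\xi'\cdot\mathbf e\ge3\kappa$ for every $\xi'\in Z$, and hence for every
subgradient $\xi'$ at $y^\circ$. It follows that
\[ y^\circ+\delta(2\kappa c-\mathbf e)\in\Omega
   \quad\text{ for small }\delta>0 . \]
So the terms of $\sum\varphi_\ell|\ell|^2e^{\ell\cdot y^\circ}$ with
$\ell\cdot\mathbf e\le\kappa d(\ell)$ have a finite sum. All but finitely
many of the other terms satisfy
$|\ell|^2\le C\sum_\gamma\ell_\gamma(\ell_\gamma-1)$, and their sum is
finite by (\ref{curves}). \qed

\bigskip

We now restrict to $\cL$ and write $g(z)$ for the restriction of $g$. The
vector $c$ is tangent to $\cL$. Call $z\in\RR^k$ {\em good} if $g(z)=0$
and $g|_\cL$ has a subgradient at $z$ with all $k$ entries positive.
Subgradients of $g|_\cL$ are restrictions of subgradients of $g$
\cite[Theorem 23.9]{Ro}. So a good point is finite, and Lemma
\ref{lemfold} applies. By the formula for $dg$, its limit vector $v$
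satisfies
\begin{equation}\label{good}
 v^\gamma>0\ \text{ for all }\gamma,\qquad
 \la\alpha_l,v\rn>0\ \text{ for }l\ge1 .
\end{equation}

\section{The other points of the torus}\label{secper}

\begin{lemma}\label{lemape} {\bf Aperiodicity Lemma}

Let $z$ be a good point.

1) If $\theta\in\RR^k$ is not in $2\pi\ZZ^k$, then $\partial_c^2\Phi$
extends holomorphically to a neighborhood of $z+i\theta$.

2) The Hessian of $g|_\cL$ at $z$ is positive definite on the kernel of
its differential.
\end{lemma}

Let $y^\circ\in\cL$ correspond to $z$, and let $v$ be its limit vector.
Put $\tilde t=t(z+i\theta)$. Define $\omega_a=\tilde t_a/t^\circ_a$ for
$|a|\ge2$ and $\omega_a=1$ for $|a|\le1$. These numbers have modulus one.
By (\ref{slice}) they equal $1$ in degree $2$, and they are constant on
the basis elements occurring in any one $\alpha_l$. Define a vector $\nu$
by
\[ \nu^a=v^a/\omega_{a^*} . \]
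The real hypersurface $g(\re y)=0$ is smooth at $\tilde t$, and its
complex tangent space is $\nu^\perp$. By Lemma \ref{lemfold} and Dini's
theorem, the series for $B$ converges uniformly on $\overline\Omega$ near
$y^\circ$. So $B$ is continuous up to this hypersurface near $\tilde t$.

\subsection{Noncharacteristic points}

{\it Claim:} If $\nu$ is not an eigenvector of $U(\tilde t)$, then $B$
extends holomorphically to a neighborhood of $\tilde t$.

{\it Proof:} Write $t=\tilde t+sc+w$ with $w\in\nu^\perp$. This is
possible because $\la\nu,c\rn=\la v,c\rn>0$. Every third derivative of
$F$ in these coordinates, except $\partial_s^3F$, is a derivative of an
entry of $B$ in a direction $w_j$. Hence
\[ c*=\frac{\partial_s^3F}{\la\nu,c\rn^2}\,\la\nu,\cdot\rn\nu+T, \]
where $T$ is linear in the $\partial B/\partial w_j$ with constant
coefficients. By the hypothesis, some entry of the commutator of $U$ with
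$\la\nu,\cdot\rn\nu$ is nonzero at $\tilde t$. The same entry of the
equation $[U,c*]=0$ can be solved for $\partial_s^3F$. We obtain a system
\[ \frac{\partial B}{\partial s}
   =\sum_jL_j(B)\frac{\partial B}{\partial w_j}, \]
with $L_j$ holomorphic near $B(\tilde t)$.

The Cauchy-Kovalevskaya theorem gives $\epsilon,\kappa>0$ with this
property: holomorphic data on $\{s=s_1,\ |w|<R\}$ which stay within
$\epsilon$ of $B(\tilde t)$ extend to a unique solution on
$\{|s-s_1|<\kappa R,\ |w|<\kappa R\}$. The constants do not depend on
$R$, because the system is invariant under dilation. Take $s_1=-\delta$
and $R=2\delta/\kappa$. For small $\delta$ the initial disc lies in
$\{\re y\in\Omega\}$, since the boundary is smooth and the disc is
parallel to its tangent space. On the disc $B$ is within $\epsilon$ of
$B(\tilde t)$, by continuity. The solution is then defined near
$\tilde t$, and it extends $B$.

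\subsection{Proof of Lemma \ref{lemape}}
For 1), by the claim, it suffices to show that $\theta\in2\pi\ZZ^k$ if
$\nu$ is an eigenvector of $U(\tilde t)$. Compare (\ref{balance}) for
$(B^\circ,v)$ with (\ref{balance}) for $(B(\tilde t),\nu)$.

Let $\omega$ be the common value of the $\omega_\gamma$. Then
$\nu_1=v_1/\omega$ and $\nu_{n-2}=v_{n-2}$. (If $n=3$, then $\omega=1$.)
So the left side is multiplied by $1/\omega$. The right side for
$(B^\circ,v)$ is a convergent sum of nonnegative terms, and each term is
multiplied by a number of modulus one. By the case of equality in the
triangle inequality, {\em every nonzero term is multiplied by}
$1/\omega$.

The classical term
$w_{|a||b|}\,t_e\la\sigma_e\sigma_a,\sigma_b\rn v^av^b$ is multiplied by
$\omega_e/(\omega_{a^*}\omega_{b^*})$. We show by induction on $j$ that
all $\omega_e$ of degree $j\le n-1$ equal $1$. This is known for $j=2$.
Let $\alpha_l$ have degree $j$, with $3\le j\le n-1$. By (\ref{good}) it
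contains a basis element $\sigma_{b^*}$ with $v^b>0$. By a) there are $e$
of degree $j-1$ and $a$ of degree $1$ with
$\la\sigma_e\sigma_a,\sigma_b\rn>0$. The corresponding term is nonzero,
by (\ref{weights}) and Lemma \ref{lemfold}. Since $\omega_{a^*}=\omega$,
we get $\omega_{b^*}=\omega_e=1$. This completes the induction, and in
particular $\omega=1$. The term with $a=b=0$ now gives $\omega_\pt=1$.

Only the degree one part of $\theta$ is left. A term coming from
$\varphi_\ell$ is multiplied by $e^{i\beta\cdot\theta}$. If $n\ge4$,
every nonzero $\varphi_\ell$ contributes to $w_{11}\la Bv_1,v_1\rn$. If
$n=3$, every nonzero $\varphi_\ell$ with $\sum_{|a|=2}\ell_a\ge2$
contributes to $w_{22}\la Bv_2,v_2\rn$, by (\ref{good}). In both cases d)
gives $e^{i\beta\cdot\theta}=1$ for all coordinate vectors $\beta$. This
proves 1).

\smallskip

The Hessian in 2) is semidefinite by convexity. Suppose it vanishes on a
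real vector $\eta\ne0$ in the kernel of $dg$. Then
$G(\zeta)=g(z+\zeta\eta)$ vanishes to order at least $3$ at $0$, and
$\re G(\zeta)\le G(\re\zeta)$ by Lemma \ref{lemfold}. We argue as in
Marcinkiewicz's theorem on characteristic functions. If $b\zeta^m$ is the
leading term of $G$, then
\[ b\,(\cos m\phi-\cos^m\phi)\le0\quad\text{ for all }\phi . \]
For $m\ge3$ the bracket is negative for small $\phi\ne0$ and positive at
$\phi=2\pi/m$. So $G\equiv0$. By Lemma \ref{lemfold}, $z+i\phi\eta$ is
then a branch point of $\partial_c^2\Phi$ for all small real $\phi$. This
contradicts 1). \qed

\section{The coefficients}

\subsection{The cone $\cC$}
Let $\cC$ be the set of positive multiples of the gradients of $g|_\cL$
at good points. Let
\[ h(x)=\sup\{x\cdot z\ |\ z\in\RR^k,\ g(z)\le0\} . \]
The set $K=\{h<\infty\}$ is a convex cone in $\RR^k_{\ge0}$. It contains
all subgradients of $g|_\cL$, so by Lemma \ref{lembal} it lies in no
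coordinate hyperplane. A point $x$ in the relative interior of $K$
therefore has positive entries. The supremum is attained for such $x$
\cite[\S 23]{Ro}, and a point where it is attained is good. So the
relative interior of $K$ lies in $\cC$.

By Lemma \ref{lemape} and the inverse function theorem, $\cC$ is open.
Hence $\cC$ is the interior of $K$, and it is nonempty and convex. The
same lemma shows that the good point $z(x)$ belonging to $x\in\cC$ is
unique and analytic in $x$. We put
\[ S(x)=-h(x)=-x\cdot z(x). \]

By b), $g$ is invariant under the flow of $E$. So every subgradient $\xi$
satisfies $\xi\cdot c=\sum_a(|a|-1)\xi_a$. This gives
$\cC\subset\overline{\cP}$, and then $\cC\subset\cP$ since $\cC$ is open.

\subsection{Proof of theorem \ref{thmpos}, part 1)}
Let the direction of $x$ range over a compact set of directions in $\cC$,
and let $z=z(x)$. Note that $x\cdot c=d$. The series for
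$\partial_c^2\Phi$ converges absolutely at $z$, so
\[ d^2\,\frac{N(x)}{m_0!\cdots m_r!}\,e^{-S(x)}
   =\frac1{(2\pi)^k}\int_{[-\pi,\pi]^k}
    \partial_c^2\Phi(z+i\theta)\,e^{-ix\cdot\theta}\,d\theta . \]
By Lemma \ref{lemape} and compactness, $\partial_c^2\Phi(z+i\theta)$ has
uniformly bounded derivatives of each order outside any neighborhood of
$\theta=0$ in the torus. By Lemma \ref{lemfold} and integration by parts,
the right side equals
\[ -\frac1{(2\pi)^k}\int\chi(\theta)\,R_1(z+i\theta)
    \sqrt{-g(z+i\theta)}\;e^{-ix\cdot\theta}\,d\theta+O(d^{-\infty}), \]
where $\chi$ is a smooth cutoff equal to $1$ near $0$.

Write $\theta=sc+\eta$ with $x\cdot\eta=0$, and put
$G(\eta)=g(z+i\eta)$. Then $g(z+i\theta)=is+G(\eta)$ and
$x\cdot\theta=sd$. By Lemma \ref{lemape},
\[ G(\eta)=-Q(\eta)+O(|\eta|^3) \]
with $Q$ a positive definite quadratic form. Take
$\chi=\chi_1(s)\chi_2(\eta)$. Choose the support of $\chi_2$ so small
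that on it $\re G\le-Q/2$, and $|G|$ is less than half the radius of an
interval about $0$ on which $\chi_1=1$.

For fixed $\eta$, expand
\[ R_1(z+i\theta)=\sum_{j<J}R_{1j}(\eta)\,(-is-G(\eta))^j
   +O(|is+G(\eta)|^J). \]
The remainder, multiplied by the square root, has $J$ bounded derivatives
in $s$. It contributes $O(d^{-J})$. For the other terms we use the
Fourier transform of a tempered distribution:
\[ \frac1{2\pi}\int_\RR(-is-G)^{j+\frac12}\,e^{-isd}\,ds
   =\frac{e^{dG}\,d^{-j-\frac32}}{\Gamma(-j-\frac12)}
   \qquad(d>0,\ \re G\le0). \]
Inserting $\chi_1$ changes this by $O(d^{-\infty})$ uniformly, since the
high derivatives of $(1-\chi_1)(-is-G)^{j+\frac12}$ are integrable. Up to
a positive factor which depends analytically on the direction of $x$, we
are left with
\[ -\sum_{j<J}\frac{d^{-j-\frac32}}{\Gamma(-j-\frac12)}
   \int\chi_2(\eta)\,R_{1j}(\eta)\,e^{dG(\eta)}\,d\eta+O(d^{-J}). \]
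By Laplace's method each integral is $d^{-(k-1)/2}$ times an asymptotic
series in $1/d$. The coefficients are analytic in the direction of $x$,
and the remainders are uniform. The leading coefficient is positive,
because $R_{10}(0)=R_1(z)>0$ and $\Gamma(-\frac12)<0$. Dividing by $d^2$
gives 1).

\subsection{Proof of theorem \ref{thmpos}, part 2)}
Let $x_1\in\cP\setminus\overline\cC$. By compactness it is enough to show
that $N(x)=0$ for all large $x$ in a conic neighborhood of $x_1$.

Choose $x_0\in\cC$. The segment $x_s=(1-s)x_0+sx_1$ lies in $\cP$ and
leaves $\cC$ at some $s_0\in(0,1)$. For $s<s_0$ put $z_s=z(x_s)$. Then
$|z_s|\to\infty$ as $s\uparrow s_0$. Otherwise a limit point would be
good, and $x_{s_0}$ would lie in $\cC$. Since $x_0$ is interior to $K$,
we have $x_0\cdot z_s\le C-\kappa|z_s|$. Also
$x_s\cdot z_s=h(x_s)\ge-C$. Hence $x_1\cdot z_s\ge\kappa|z_s|$ for $s$
near $s_0$, and therefore
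\[ x\cdot z_s\ge\kappa\,|x|\,|z_s| \]
for all $x$ in a conic neighborhood of $x_1$.

The bound (\ref{bound}) passes to the limit at $z_s$. There the
$v^\gamma$ are the degree one entries of $x_s/(x_s\cdot c)$, so they are
bounded below. Thus $\Phi_{\gamma\gamma}(z_s)\le Ce^{C|z_s|}$ for all
$\gamma$.

Suppose $N(x)\ne0$ for a large $x$ in our neighborhood. As $x_1\in\cP$,
this $x$ has many insertions of degree $n-1$. So it contributes to some
$\Phi_{\gamma\gamma}$, and
$\Phi_{\gamma\gamma}(z_s)\ge\kappa_x\,e^{x\cdot z_s-C|z_s|}$ with
$\kappa_x>0$ independent of $s$. Letting $s\uparrow s_0$ we get
$\kappa|x|\le2C$, where $\kappa$ and $C$ do not depend on $x$. \qed

\subsection{Proof of main theorem \ref{thmmain}}
By Theorem \ref{thmpos} it suffices to show that the Gromov-Witten
potentials in Theorem \ref{thmmain} are positive. We do this in the next
two sections.

\section{The flag manifolds}\label{secflag}

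Let $X=G/P$, let $H=H^*(X,\RR)$ with the Schubert basis, and let
$c=c_1(TX)$. The coefficient $\varphi_\ell$ is the invariant of class
$\beta$ with $\ell_a$ insertions of $\sigma_a$ for $|a|\ge2$, divided by
$\prod_{|a|\ge2}\ell_a!$.

\subsection{Conditions a), b) and c)}
Condition a) holds by Kleiman's transversality theorem and the ampleness
of $c$. The invariants count maps from $\PP^1$ which send the marked
points to general translates of Schubert varieties, and the quantum
product is associative \cite{FuP}. The matrix of small quantum
multiplication by $c_1(TX)$ in the Schubert basis, with all quantum
parameters equal to $1$, is irreducible \cite{CL}. This gives b) and c).

\subsection{Condition d)}\label{conditiond}
Let $D$ be very ample. An extra insertion of $D^2$ amounts to the divisor
of curves meeting a linear subspace of codimension two. This divisor is
the pullback of an ample class on the Chow variety. It is nef, and its
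top power is positive on every complete family which is generically
finite over its image in the Chow variety.

A coordinate vector $\beta$ is the class of a Schubert curve. The stable
maps of this class are determined by their images, and they form a family
of dimension $n-3+d\ge2$. So the invariant with $n-3+d$ insertions of
$D^2$ is positive. This is the second half of d).

For the first half, let $m$ be three times the number of basis elements
of degree at least $2$. Compose a very free rational curve with a cover
of large degree and deform it. As $n\ge3$, we get a family of embedded
rational curves through $m$ general points \cite[II.3]{Kol}, whose class
has all coordinates at least $3$. Require the marked points to lie on
three general translates of each Schubert variety of codimension at least
$2$. This cuts out a nonempty family of the expected dimension. Its
curves pass through three general points, so they lie in none of the
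translates. The marked points are thus determined by the curve up to a
finite choice. Adding insertions of $D^2$ gives a positive invariant, and
this proves d).

\subsection{Condition e)}
The genus zero potential of a Fano manifold whose cohomology is generated
by divisors converges near the large radius limit \cite{Ir}; see also
\cite{HM}. This applies to the complete flag manifold $Y$ of $G$. So an
invariant of $Y$ of anticanonical degree $d'$, with $m$ Schubert
insertions of degree at least $2$, is at most $C^{d'}m!$. We deduce the
same bound for $X$.

Let $\pi:Y\to X$ be the projection. Fix general translates
$X_1,\dots,X_m$ of Schubert varieties which cut out finitely many pointed
maps $f:\PP^1\to X$ of class $\beta$. Each $f$ lifts to $Y$, since $\pi$
is Zariski locally trivial. Choose a lift of least anticanonical degree
and let $\tilde\beta$ be its class. The lifts of $f$ of this class form a
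complete family, because a reducible limit would contain a lift of
smaller degree. By the rigidity lemma, evaluation at the first marked
point is a finite map from this family to a fibre of $\pi$.

By Kleiman's theorem, applied to the $\pi^{-1}(X_i)$, the family has pure
dimension
\[ \delta=\int_{\tilde\beta}c_1(TY)+\dim Y-d-n . \]
So $\delta\le\dim Y-n$, that is, $\int_{\tilde\beta}c_1(TY)\le d$.
Moreover, some lift sends the first marked point to a given general
linear section of $Y$ of codimension $\delta$. If $\tilde D$ is the
hyperplane class of $Y$, we conclude that
\[ \la\sigma_{a_1},\dots,\sigma_{a_m}\rn^X_\beta\ \le\
   \sum_{\tilde\beta}\la\tilde D^\delta\pi^*\sigma_{a_1},
   \pi^*\sigma_{a_2},\dots,\pi^*\sigma_{a_m}\rn^Y_{\tilde\beta}. \]
The sum is over the effective classes above $\beta$ with
$0\le\delta\le\dim Y-n$, and their number is polynomial in $d$. Since
$m\le d+n-3$ and $m!\le(\dim H)^m\prod_{|a|\ge2}\ell_a!$, we get
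$\varphi_\ell\le C^{d(\ell)}$. This implies e).

\section{Hypersurfaces}

Let $X\subset\PP^{n+1}$ be smooth of degree $e\le n-1$, with $n\ge3$ and
hyperplane class $D$. Its index is $\iota=n+2-e\ge3$. The invariants do
not change under deformation, so we may take $X$ general. Let $H$ have
the basis $1,D,\dots,D^n$, and let $c=\iota D$. Divide both the pairing
and the potential by $e$. This does not change the quantum product.
Condition a) is clear.

By a theorem of Riedl and Yang \cite{RY}, the spaces of genus zero stable
maps to a general hypersurface of degree $e\le n-1$ in $\PP^{n+1}$ are
irreducible local complete intersection stacks of the expected dimension.
So the invariants are intersection numbers of nef divisors on fundamental
classes. This gives b).

An invariant with exactly one primitive insertion and all other
insertions in $H$ vanishes, because monodromy fixes no nonzero primitive
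class. So $H$ is closed under the quantum product at $t\in H$, and the
product is associative. At $t=0$ the product $D*D^j$ contains $D^{j+1}$
for $j<n$. For $\iota-1\le j\le n$ it contains $D^{j+1-\iota}$, with a
coefficient which counts lines. These coefficients are those of the
polynomial
\[ e\prod_{i=1}^{e-1}\big(i+(e-i)T\big), \]
see \cite{Be}, so they are positive. Hence $c*$ is irreducible, and c)
holds.

Condition d) is proved as in \ref{conditiond}, with lines in place of
Schubert curves and general linear sections in place of translates.
Finally, the invariants of degree $d'$ with $m$ insertions of powers of
$D$ are at most $C^{d'+m}m!$ by \cite{Z1}. This gives e), and completes
the proof of Theorem \ref{thmmain}.

\end{document}
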